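\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\Id}{\mathbb I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sE}{\mathsf E}
\newcommand{\sn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\wk}{\rightharpoonup}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
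\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Hydrodynamic limit of the abelian Higgs model]
{Relativistic magnetohydrodynamics as the hydrodynamic limit of the abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the abelian Higgs equations in three space dimensions with a magnetic field comparable to the first critical field, so that the number of vortex strings diverges. We let the penetration depth tend to zero and the Ginzburg-Landau parameter tend to infinity, at arbitrary relative rates. We prove that solutions converge to the zero-temperature relativistic magnetohydrodynamics of a type II superconductor for as long as the limit flow is smooth. No symmetry is imposed, and the only requirement on the data is weak convergence of energy, momentum and magnetic field. We construct such data for every smooth flow, and deduce that every smooth periodic solution of force-free electrodynamics is a limit of abelian Higgs fields. The proof is a relative energy argument. Its main step bounds the transverse stress of the strings linearly by the relative energy, by comparing the rank of a divergence-free tensor with an entropy along the heat flow.
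\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the abelian Higgs equations
\begin{equation}\label{AH}
\begin{aligned}
D^\mu D_\mu\phi+\frac{\kappa^2}{\lambda^2}(1-|\phi|^2)\phi&=0\\
\lambda^2N\,\del^\mu F_{\mu\nu}+\langle i\phi,D_\nu\phi\rangle&=0
\end{aligned}
\qquad x\in\R^3,\ t>0,
\end{equation}
on Minkowski space with metric $g=\operatorname{diag}(-1,1,1,1)$. The unknowns are a complex function $\phi$ and a real one-form $A$. We write $F=dA$, $D=\del-iNA$ and $\langle z,z'\rangle=\Re(\bar zz')$. The parameter $\lambda$ is the penetration depth, measured in units of the macroscopic length, and $\kappa$ is the Ginzburg-Landau parameter up to a factor $\sqrt2$. The constant $N$ only fixes the unit of the electromagnetic field. We take
\begin{equation}\label{defN}
N=\frac{L}{2\lambda^2}\,,\qquad L=\log\kappa\,,
\end{equation}
so that the first critical field equals one to leading order. A magnetic field of size one is then carried by about $N/2\pi$ vortex strings \cite{NO73} per unit area.

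On scales much larger than $\lambda$ these strings are expected to move as a fluid, governed by the conservation of magnetic flux, energy and momentum:
\begin{equation}\label{MHD}
dF=0\,,\qquad \del^\mu\TT_{\mu\nu}(F)=0\,,\qquad \TT(F)=\tfrac12b^2g-b(b+h)\,\Pi\,.
\end{equation}
Here the electric and magnetic parts of $F$ are required to satisfy
\begin{equation}\label{constr}
E\cdot B=0\,,\qquad b^2:=|B|^2-|E|^2>0\,.
\end{equation}
The kernel of $F$ is then a timelike plane, and $\Pi$ is the orthogonal projection onto it. The constant $h\ge0$ is the line tension per unit flux, and $h=1$ in the units \eqref{defN}. Stresses of this type are used for the superconducting cores of neutron stars \cite{EP77,GAS11}. In covariant form \eqref{MHD} is a perfect string fluid \cite{SV15}, also known as zero-temperature magnetohydrodynamics \cite{GHI17}. It is the theory of \cite{GI19} with pressure law $p(\mu)=\frac12(\mu-h)^2$. For $h=0$ it is force-free electrodynamics \cite{BZ77}. These models have been obtained by formal averaging or by symmetry arguments. To our knowledge it has remained open to derive them from the field equations of a gauge theory; for quantum electrodynamics the difficulty is noted in \cite{GI19}. We solve this problem for \eqref{AH}.

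The earlier rigorous work is of two kinds. For hyperbolic equations it treats a bounded number of vortices. Point vortices of \eqref{AH} in the plane are studied in \cite{St94,GS06,Yu11}, and those of the equation without gauge field in \cite{Je99,Li99}. The motion of a string along a timelike minimal surface is established by Jerrard \cite{Je11} without gauge field and by Czubak and Jerrard \cite{CJ15} for \eqref{AH}; see also \cite{BNO10}. A diverging number of vortices has been treated for parabolic and Schr\"odinger dynamics \cite{KS14,JS15,Se17,DS18}, where the limit is a nonlocal mean-field equation and the vortices have no inertia. In the regime considered here the strings move at relativistic speed. Their inertia, their tension and the magnetic pressure all contribute at leading order, and the limit is a hyperbolic system of conservation laws.

Our results hold for arbitrary sequences $\lambda\to0$, $\kappa\to\infty$.
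\begin{itemize}
\item[(i)] Theorem \ref{th:limit} is the hydrodynamic limit. Suppose that the energy, momentum and magnetic field of solutions of \eqref{AH} converge weakly at $t=0$ to those of a smooth solution $\bar F$ of \eqref{MHD}. Then they do so at all times of smooth existence, and $F\to\bar F$ strongly in $L^2_{\rm loc}$. This follows from a stability estimate, Theorem \ref{th:stab}.
\item[(ii)] Theorem \ref{th:data} provides such initial data for every smooth $\bar F$.
\item[(iii)] Theorem \ref{th:ffe} shows that every smooth periodic force-free field is a limit of solutions of \eqref{AH}, with field strengths large compared with the first critical field.
\end{itemize}

We use the relative energy method of Dafermos and DiPerna \cite{Da79,Di79}. As in the work of Giesselmann, Lattanzio and Tzavaras \cite{GLT17} on Hamiltonian flows and of Serfaty \cite{Se17} on vortices, the relative energy changes at a rate given by a relative stress. The line energy of the strings is subtracted by testing the flux against a unit tangent field, as in \cite{Je11,JSm15}. The task is to bound the relative stress \emph{linearly} by the relative energy. Energy lower bounds achieve this for all components except the trace-free stress $\Sigma$ in the plane transverse to the strings. For $\Sigma$ they give only a square root, and they cannot give more: an elliptic deformation of the vortices of size $\delta$ costs energy $\delta^2$ and produces stress $\delta$. A square root is useless in Gronwall's inequality.

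We recover the linear bound from the conservation laws. If $\Sigma$ is too large, the energy-momentum tensor has rank at least three. A divergence-free tensor of rank three cannot concentrate on two-dimensional world sheets \cite{ADHR19}. We need a quantitative form of this fact which does not depend on the number or the regularity of the sheets, and we obtain it from an entropy computation along the heat flow. Heat flow and entropy arguments for measures with differential constraints appear in the recent papers \cite{GR26,DGPR26}. The inequality that we need is proved in full below.

Section \ref{sec:rel} contains the conservation laws and the relative energy identity. In Section \ref{sec:stress} we estimate the stress of the strings, first in a cell of size $\lambda$ and then on the macroscopic scale. Stability and convergence are proved in Section \ref{sec:conv}. Section \ref{sec:data} treats the initial data and the force-free limit. Appendix \ref{app:sym} shows that \eqref{MHD} is locally well posed.

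\section{Conservation laws and the relative energy}\label{sec:rel}

Greek indices refer to Cartesian coordinates, and $t$ denotes the time component. We put $E_i=F_{it}$, $F_{ij}=\epsilon_{ijl}B_l$ and $|F|^2=|E|^2+|B|^2$.

\subsection{The field equations}
Define
\begin{gather*}
K_{\mu\nu}=\frac{\langle D_\mu\phi,D_\nu\phi\rangle}{\lambda^2N^2}\,,\qquad
V=\frac{\kappa^2}{L^2}(1-|\phi|^2)^2,\\
M_{\mu\nu}(F)=F_{\mu\alpha}F_\nu{}^\alpha-\tfrac14g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}.
\end{gather*}
The Lagrangian of \eqref{AH} is $-\frac12K^\mu{}_\mu-V-\frac14F_{\mu\nu}F^{\mu\nu}$, so smooth solutions satisfy
\begin{equation}\label{cons}
\del^\mu T_{\mu\nu}=0\,,\qquad T=K-\big(\tfrac12K^\alpha{}_\alpha+V\big)g+M(F)\,.
\end{equation}
The energy and momentum densities are
\[
e=T^{tt}=\tfrac12\sum_\mu K_{\mu\mu}+V+\tfrac12|F|^2,\qquad P^i=T^{ti}.
\]
Since $|P|\le e$, we have
\begin{equation}\label{cone}
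\int_{|x|<R-t}e(t,x)\,dx\le\int_{|x|<R}e(0,x)\,dx\,.
\end{equation}

With $j_\mu=\langle i\phi,D_\mu\phi\rangle$, the normalized vorticity is the closed two-form
\[
\omega=F+\frac1N\,dj\,,\qquad
\omega_{\mu\nu}=\frac2N\langle iD_\mu\phi,D_\nu\phi\rangle+(1-|\phi|^2)F_{\mu\nu}\,.
\]
Using $|\phi|\le1+\big|1-|\phi|^2\big|$ we find, for arbitrary fields,
\begin{equation}\label{crude}
|\omega|\le CLe\,,\qquad \frac{|j|}{N}\le C\lambda\Big(\sqrt e+\frac L\kappa\,e\Big).
\end{equation}
Finally, for $z\in\R^4$ the rescaling
\begin{equation}\label{scale}
\phi'(y)=\phi(z+\lambda y)\,,\qquad A'(y)=\lambda^{-1}A(z+\lambda y)
\end{equation}
takes solutions with parameters $(\lambda,\kappa)$ to solutions with parameters $(1,\kappa)$. It preserves the values of $K$, $V$, $F$ and $\omega$ at corresponding points.

\subsection{The string fluid}\label{sec:fluid}
Let $\bar F$ be a smooth solution of \eqref{MHD}--\eqref{constr} with $h=1$. From now on $b>0$ and $\Pi$ refer to $\bar F$, as do
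\[
v=\frac{\bar E\times\bar B}{|\bar B|^2}\,,\qquad
\gamma=(1-|v|^2)^{-1/2},\qquad \sn=\frac{\bar B}{|\bar B|}\,.
\]
Then $\bar E=\bar B\times v$ and $|\bar B|=\gamma b$. The kernel of $\bar F$ is spanned by $e_0=\gamma(1,v)$ and $e_3=(0,\sn)$. We complete these vectors to a smooth positively oriented orthonormal frame $(e_0,e_1,e_2,e_3)$, with dual forms $e^0,\dots,e^3$. In this frame
\[
\bar F=b\,e^1\wedge e^2,\qquad \Pi=-e_0\otimes e_0+e_3\otimes e_3\,,\qquad \TT(\bar F)=M(\bar F)-b\,\Pi\,.
\]

For every closed two-form $F$,
\begin{equation}\label{divM}
\del^\mu M_{\mu\nu}(F)=F_{\nu\alpha}I^\alpha,\qquad I^\alpha=\del_\mu F^{\mu\alpha}.
\end{equation}
Put $\Gamma_{ijl}=g(\nabla_{e_i}e_j,e_l)=-\Gamma_{ilj}$ for $0\le i,j,l\le3$. Contracting $\del^\mu\TT_{\mu\nu}(\bar F)=0$ with $e_1$ and $e_2$ gives, in frame components,
\begin{equation}\label{force}
\Gamma_{001}-\Gamma_{331}=-\bar I^2,\qquad \Gamma_{002}-\Gamma_{332}=\bar I^1.
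\end{equation}
The kernel of a closed two-form of constant rank is involutive. Hence
\begin{equation}\label{frob}
\Gamma_{03a}=\Gamma_{30a}\,,\qquad a=1,2.
\end{equation}

\subsection{The relative energy identity}
Let $(\phi,A)$ solve \eqref{AH}, and let $G^{\mu\nu}=\frac12\epsilon^{\mu\nu\alpha\beta}F_{\alpha\beta}$ with $\epsilon^{0123}=1$. We define the modulated tensor and the relative energy current by
\begin{equation}\label{defJ}
\hat T=T-M(F)+M(F-\bar F)\,,\qquad
\cJ^\mu=-\hat T^{\mu\nu}(e_0)_\nu-G^{\mu\nu}(e_3)_\nu\,.
\end{equation}

\begin{lemma}[Balance of relative energy]\label{lem:id}
We have
\begin{equation}\label{id}
\del_\mu\cJ^\mu=F(e_0,\bar I)-\hat T^{\mu\nu}\del_\mu(e_0)_\nu-G^{\mu\nu}\del_\mu(e_3)_\nu\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{cons} and \eqref{divM},
$\del^\mu\hat T_{\mu\nu}=-F_{\nu\alpha}\bar I^\alpha-\bar F_{\nu\alpha}(I-\bar I)^\alpha$.
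The last term vanishes on $e_0$. Moreover $\del_\mu G^{\mu\nu}=0$ because $dF=0$.
\end{proof}

We need two expressions for the density $\cJ^t$. When \eqref{defJ} is expanded, the terms linear in $E$ cancel because $\bar E=\bar B\times v$. This leaves
\begin{equation}\label{affine}
\cJ^t=\gamma\big(e-v\cdot P+\tfrac12b^2\big)-(1+b)\,B\cdot\sn\,.
\end{equation}
Thus $\cJ^t$ is an affine function of the conserved densities $(e,P,B)$. It vanishes at the values
\[
(\bar e,\bar P,\bar B)=\big(\TT^{tt}(\bar F),\TT^{ti}(\bar F),\bar B\big),
\]
since $\bar e-v\cdot\bar P=b+\frac12b^2$. Separating the two fields gives instead
\begin{gather*}
\cJ^t=\frac{K(e_0,e_0)}{2\gamma}+\gamma V+\cW
+\gamma\Big(\tfrac12|F-\bar F|^2-v\cdot\big((E-\bar E)\times(B-\bar B)\big)\Big),\\
\cW=\frac\gamma2\,(\delta^{ij}-v^iv^j)K_{ij}-B\cdot\sn\,,
\end{gather*}
where $i,j$ run over the spatial coordinates. Consequently, on each compact set there are $c,C>0$ with
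\begin{equation}\label{coerc}
\cJ^t\ge c\,e-C\,,\qquad \cJ^t\ge\cW+c\,|F-\bar F|^2.
\end{equation}

\section{Estimates for the stress of the strings}\label{sec:stress}

In Sections \ref{sec:conc}--\ref{sec:trans} we work at the scale of the penetration depth, so that $\lambda=1$ and $N=L/2$. Numerical indices refer to the coordinates $y^0,\dots,y^3$. Let $\cO$ be the unit ball of $\R^4$, and fix $\zeta\in C_c^\infty(\cO)$ with $\zeta\ge0$ and $\int\zeta=1$. We consider a sequence of smooth fields with
\begin{equation}\label{bdd}
\kappa\to\infty\,,\qquad \int_\cO e\le C\,,
\end{equation}
and suppress its index. The transverse energy and the trace-free transverse stress are
\[
k=\tfrac12(K_{11}+K_{22})\,,\qquad \Sigma=(K_{ab}-k\,\delta_{ab})_{a,b=1,2}\,.
\]
Since $K$ is positive semidefinite, $|\Sigma|\le k$ in operator norm.

\subsection{Concentration of the energy}\label{sec:conc}
We use the vortex ball lower bound and the Jacobian estimate in the following form.

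\begin{theorem}[{\cite[Theorems 4.1 and 6.1]{SS07}}]\label{th:SS}
There are $C,\eps_0>0$ with the following property. Let $\eps<\eps_0$ and $\eps^{1/4}<r_0<1$. Let $(u,a)$ be smooth on a closed unit square, with vorticity $\Omega=\curl\big(a+\langle iu,(\nabla-ia)u\rangle\big)$ and energy
\[
\sE=\frac12\int|(\nabla-ia)u|^2+(\curl a)^2+\frac{(1-|u|^2)^2}{2\eps^2}\ \le\ \eps^{-1/2}.
\]
Then there are points $x_i$ and integers $d_i$ such that $d=\sum|d_i|$ satisfies
\[
d\le\frac{C\sE}{|\log\eps|}\,,\qquad
\sE\ge\pi d\Big(\log\frac{r_0}{d\eps}-C\Big)\quad\text{if }d\ne0\,,
\]
and, for every $\vartheta$ with compact support in the open square,
\[
\Big|\int\vartheta\,\Omega-2\pi\sum d_i\vartheta(x_i)\Big|\le Cr_0(1+\sE)\|\vartheta\|_{C^1}.
\]
\end{theorem}

The next lemma finds the energy required by the vorticity in a set which has codimension two in space-time. It does not use the equations.

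\begin{lemma}[Concentration]\label{lem:conc}
Assume \eqref{bdd}. Let $0<\delta<1/10$ and $r=\kappa^{-\delta}$. There are open sets $U\subset\R^4$, whose $r$-neighborhoods have measure at most $CL^6r^2$, such that
\begin{equation}\label{conc}
(1-6\delta)\Big|\int\zeta\,\omega_{12}\Big|\le\int_U\zeta k+o(1)\,.
\end{equation}
\end{lemma}

\begin{proof}
Constants may depend on $\delta$, and $\kappa$ is large. Let $Q=(-\frac12,\frac12)^4$ and choose $\vartheta\in C_c^\infty(Q)$ with $0\le\vartheta\le1$ and $\int\vartheta\ge1-\delta$. For $z\in\supp\zeta$ put
\[
u(y)=\phi(z+ry)\,,\quad a(y)=rNA(z+ry)\,,\quad \eps=\kappa^{2\delta-1},\quad
\Theta(z)=r^2N^2\fint_{z+rQ}e\,.
\]
Consider the squares in $Q$ on which $(y^0,y^3)$ is constant. On them the vorticity of $(u,a)$ is $\Omega=r^2N\omega_{12}$, and the energy density in Theorem \ref{th:SS} equals
\[
r^2N^2\big(k+r^2(\tfrac12F_{12}^2+V)\big).
\]
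Let $\sE(y^0,y^3)$ be the energy of the square, and let $f(y^0,y^3)=\int\vartheta\,\Omega\,dy^1dy^2$. We claim that
\begin{equation}\label{slice}
|f|\le\frac{2\sE}{(1-5\delta)L}\,\mathbf 1_{\{\sE\ge1\}}+Cr^2(1+\sE)\,.
\end{equation}
If $\sE\le L^3$, apply Theorem \ref{th:SS} with $r_0=r^2$. Then $d\le CL^2$ and $\log(r_0/\eps)=(1-4\delta)L$, so $\sE\ge\pi d(1-5\delta)L$. In particular $d=0$ when $\sE<1$, and \eqref{slice} follows. If $\sE>L^3$, we integrate by parts in the term of $\Omega$ containing $u$, and obtain $|f|\le C(\sqrt{\sE}+\eps\sE)\le\sE/L$. This proves the claim. Integrating it gives
\begin{equation}\label{high}
\Big|\int f\Big|\le\frac{r^2N}{1-5\delta}\fint_{z+rQ}k+Cr^2(1+\Theta)\,.
\end{equation}

There is a better bound when $\Theta$ is small. Since $\omega$ is closed, $\del_l\omega_{12}=\del_1\omega_{l2}-\del_2\omega_{l1}$ for $l=0,3$. Together with \eqref{crude} this yields $\|\nabla f\|_{L^1}\le C\Theta$. The function $f$ has compact support, so the Sobolev inequality in the plane gives $\|f\|_{L^2}\le C\Theta$. The set $\{\sE\ge1\}$ has area at most $2\Theta$. We use the Cauchy-Schwarz inequality on this set and \eqref{slice} on its complement:
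\begin{equation}\label{low}
\Big|\int f\Big|\le C\Theta^{3/2}+Cr^2.
\end{equation}

Let $Z=\{z\in\supp\zeta:\Theta(z)>L^{-4}\}$ and $U=Z+rQ$. Use \eqref{high} on $Z$ and \eqref{low} elsewhere, and divide by $r^2N$. For all $z\in\supp\zeta$ we get
\[
\Big|\int_Q\vartheta(y)\,\omega_{12}(z+ry)\,dy\Big|
\le\frac{\mathbf 1_Z(z)}{1-5\delta}\fint_{z+rQ}k+\frac CL\Big(1+\fint_{z+rQ}e\Big).
\]
Multiply by $\zeta(z)$ and integrate. Replacing $\zeta(z)$ by $\zeta(z+ry)$ causes an error $O(rL)$, by \eqref{crude} and \eqref{bdd}. This proves \eqref{conc}.

Finally, take a maximal disjoint family of cubes $z+rQ$ with $z\in Z$. Each carries energy at least $r^2N^{-2}L^{-4}$, so there are at most $CL^6r^{-2}$ of them. The concentric cubes of side $5r$ cover the $r$-neighborhood of $U$.
\end{proof}

Lemma \ref{lem:conc} applies in any linear coordinates, since a change of coordinates alters $e$ by a bounded factor and the shape of $\cO$ plays no role. Letting $\delta\to0$ we obtain, for all $u,w\in\R^4$,
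\begin{equation}\label{product}
2\Big|\int\zeta\,\omega(u,w)\Big|\le\int\zeta\big(K(u,u)+K(w,w)\big)+o(1)\,.
\end{equation}
This is a version of the product estimate of Sandier and Serfaty \cite{SS04}.

\subsection{Rank and entropy}
For $\eta>0$ and a symmetric matrix $\tau$ with singular values $t_i$, let
\[
\cR_\eta(\tau)=\tr\big[\tau^2(\tau^2+\eta^2\Id)^{-1}\big]=\sum_i\frac{t_i^2}{t_i^2+\eta^2}\,.
\]
This is a regularized rank. In the next lemma, the first two terms on the right are the total mass times an average dimension of $m$ between the scales $\sqrt{s_0}$ and $1$.

\begin{lemma}[Rank is bounded by dimension]\label{lem:rank}
Let $m\ge0$ be a function, not identically zero, and let $S$ be a field of symmetric matrices, both smooth with compact support in $\R^4$. Assume that
\[
|S|\le C_*m\,,\qquad |\div S|^2\le m\,\tilde m
\]
for some integrable $\tilde m\ge0$. Put $m_s=e^{s\Delta}m$, $S_s=e^{s\Delta}S$ and $\cH(s)=\int m_s\log m_s$, where $\Delta$ is the Euclidean Laplacian. For $0<s_0<1$ and $\ell=\frac12\log(1/s_0)$,
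\begin{equation}\label{rank}
\frac1\ell\int_{s_0}^1\int m_s\,\cR_\eta\Big(\frac{S_s}{m_s}\Big)\,dy\,\frac{ds}{2s}
\le4\int m-\frac{\cH(s_0)-\cH(1)}{\ell}+C\,\frac{1+\sqrt\ell}{\ell}\int(m+\tilde m)\,,
\end{equation}
where $C$ depends only on $C_*$ and $\eta$.
\end{lemma}

\begin{proof}
Let $\tau=S_s/m_s$, so that $|\tau|\le C_*$. The function $m_s$ has Gaussian decay, while the derivatives of $\tau$ and of $\log m_s$ grow at most polynomially. This justifies the integrations by parts below.

The matrix $\nabla^2\log m_s+\Id/2s$ is $(2s)^{-2}$ times a covariance matrix, and is therefore nonnegative. It follows that
\[
\mathcal I(s):=\int m_s|\nabla\log m_s|^2=-\int m_s\,\Delta\log m_s=-\cH'(s)\le\frac2s\int m\,.
\]
With the Hilbert-Schmidt norm we have $(\del_s-\Delta)(|S_s|^2/m_s)=-2m_s|\nabla\tau|^2$. Hence $\mathcal D(s)=\int m_s|\nabla\tau|^2$ satisfies
\[
\int_{s_0}^1\mathcal D(s)\,ds\le C\int m\,.
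\]

Let $Y=\tau(\tau^2+\eta^2\Id)^{-1}$. Then $|Y|\le C$, $|\nabla Y|\le C|\nabla\tau|$, and $\tau Y$ is symmetric with $\tau Y\le\Id$ and $\tr(\tau Y)=\cR_\eta(\tau)$. The scalar product of $\Id-\tau Y$ with $\nabla^2\log m_s+\Id/2s$ is nonnegative. Multiplying it by $m_s$ and integrating gives
\[
\frac1{2s}\int m_s\cR_\eta(\tau)\le\frac4{2s}\int m+\cH'(s)-\int(S_sY):\nabla^2\log m_s\,.
\]
We integrate by parts in the last term and use $|\div S_s|^2\le m_s\,e^{s\Delta}\tilde m$. The term is then bounded by
\[
C\int\big(|\div S_s|+m_s|\nabla\tau|\big)|\nabla\log m_s|
\le C\,\mathcal I(s)^{1/2}\Big(\int\tilde m+\mathcal D(s)\Big)^{1/2}.
\]
Since $\int_{s_0}^1\mathcal I\le4\ell\int m$, integration in $s$ yields \eqref{rank}.
\end{proof}

\subsection{The transverse stress}\label{sec:trans}
Given a constant two-form $F_*$, set
\begin{equation}\label{defrho}
\rho=K_{00}+K_{33}+V+|F-F_*|^2.
\end{equation}

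\begin{proposition}[Linear bound in a cell]\label{prop:cell}
Assume \eqref{bdd} and let the fields solve \eqref{AH}. Then
\begin{equation}\label{cell}
\Big|\int\zeta\,\Sigma\Big|\le4\int\zeta\,(k-\omega_{12})+C_0\int\zeta\rho+o(1)\,,
\end{equation}
where $C_0$ depends only on an upper bound for $|F_*|$.
\end{proposition}

\begin{proof}
Regard $T=(T^{\mu\nu})$ as a symmetric matrix. It is divergence free, and $|T|\le C_1(k+\rho+1)$. Fix a small $\eta>0$ and define
\[
m=\zeta\,(k+\rho+1)\,,\qquad S=\zeta\,(T+\Lambda\mathsf J)\,,\qquad
\mathsf J=\operatorname{diag}(1,1,1,-1)\,,\qquad \Lambda=\frac{C_1+1}{\eta}\,.
\]
The constant matrix $\Lambda\mathsf J$ gives $S$ full rank away from the strings. We have $\div S=(T+\Lambda\mathsf J)\nabla\zeta$, and $|\nabla\zeta|^2\le C\zeta$ because $\zeta$ is smooth and nonnegative. So Lemma \ref{lem:rank} applies, with $\tilde m$ a constant multiple of $(k+\rho+1)\mathbf 1_\cO$. For fixed $\eta$, the integral of $m+\tilde m$ is bounded.

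\smallskip\noindent
\emph{Step 1: a lower bound for the rank.}
Denote by $k_s,\rho_s,\Sigma_s,\zeta_s$ the images of $\zeta k,\zeta\rho,\zeta\Sigma,\zeta$ under $e^{s\Delta}$. Then $m_s=k_s+\rho_s+\zeta_s$ and $|\Sigma_s|\le k_s$. We show that, pointwise,
\begin{equation}\label{pointwise}
m_s\,\cR_\eta\Big(\frac{S_s}{m_s}\Big)\ge2k_s+4\zeta_s+\tfrac12|\Sigma_s|-C\rho_s-C\eta\,m_s\,.
\end{equation}
In this step all constants depend only on the bound for $|F_*|$, and not on $\eta$.

If $\zeta_s\ge\eta m_s$, the choice of $\Lambda$ makes all singular values of $S_s/m_s$ at least one. Then $\cR_\eta\ge4-4\eta^2$, and \eqref{pointwise} holds. If $\rho_s\ge c_0m_s$, with a small constant $c_0$ chosen below, the right side of \eqref{pointwise} is nonpositive once $C\ge4/c_0$.

It remains to treat the case $\zeta_s<\eta m_s$, $\rho_s<c_0m_s$, where we may assume $\eta\le c_0$. Split the indices into $\{0,3\}$ and $\{1,2\}$. We have $|M(F)|\le C(\rho+1)$ and $|K_{03}|\le\rho$, as well as $K_{0a}^2+K_{3a}^2\le2k\rho$ for $a=1,2$. By \eqref{cons}, therefore,
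\[
S_s=\begin{pmatrix}\mathsf A&\mathsf C\\ \mathsf C^T&\mathsf D\end{pmatrix},\qquad
\begin{aligned}
\mathsf A&=(k_s+\Lambda\zeta_s)\operatorname{diag}(1,-1)+O(\rho_s+\zeta_s)\,,\\
\mathsf D&=\Sigma_s+\Lambda\zeta_s\Id+O(\rho_s+\zeta_s)\,,\\
|\mathsf C|^2&\le Cm_s(\rho_s+\zeta_s)\,.
\end{aligned}
\]
If $c_0$ is small, then $|\mathsf A^{-1}|\le4/m_s$ and $|\mathsf A^{-1}\mathsf C|\le C$. Thus $S_s$ is congruent to $\operatorname{diag}(\mathsf A,\mathsf D')$ through a bounded matrix with bounded inverse, where
\[
\mathsf D'=\mathsf D-\mathsf C^T\mathsf A^{-1}\mathsf C=\Sigma_s+\Lambda\zeta_s\Id+O(\rho_s+\zeta_s)\,.
\]
The eigenvalues of $\Sigma_s$ are $\pm|\Sigma_s|$, so $|\mathsf D'|\ge|\Sigma_s|-C(\rho_s+\zeta_s)$. The singular values $t_1\ge\dots\ge t_4$ of $S_s/m_s$ satisfy
\[
t_2\ge c\,,\qquad t_3\ge c\min\{1,|\mathsf D'|/m_s\}\,.
\]
Assume $\eta<c$. If $t_3\ge\eta$, then $\cR_\eta\ge\frac52-C\eta^2$. If $t_3<\eta$, then $|\Sigma_s|\le C(\rho_s+\eta m_s)$ and $\cR_\eta\ge2-C\eta^2$. Both alternatives imply \eqref{pointwise}.

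\smallskip\noindent
\emph{Step 2: a lower bound for the entropy.}
Take $\delta$, $r$ and $U$ from Lemma \ref{lem:conc}, and let $W$ be the $r$-neighborhood of $U$. Choose $s_0=(r/L)^2$, so that $\ell=(1+o(1))\delta L\to\infty$. We use the inequality $a\log a\ge a\sigma-e^{\sigma}$ with $a=m_{s_0}(y)$ and
\[
\sigma=\mathbf 1_W(y)\log(L^{-6}r^{-2})-|y|^2.
\]
Since $|W|\le CL^6r^2$, it gives
\[
\cH(s_0)\ge(2-o(1))\,\ell\int_Wm_{s_0}-C\,.
\]
The heat kernel at time $s_0$ has mass $1-o(1)$ in the ball of radius $r$. Hence $\int_Wm_{s_0}\ge\int_U\zeta k-o(1)$. Moreover $\cH(1)\le\int m_1^2\le C$. By \eqref{conc},
\begin{equation}\label{entropy}
\frac{\cH(s_0)-\cH(1)}{\ell}\ge2(1-6\delta)\Big|\int\zeta\,\omega_{12}\Big|-o(1)\,.
\end{equation}

\smallskip\noindent
\emph{Step 3: conclusion.}
Insert \eqref{pointwise} and \eqref{entropy} into \eqref{rank}. The heat flow preserves integrals, and $\int|\Sigma_s|\ge|\int\zeta\Sigma|$. The terms $4\int\zeta$ cancel, and we are left with
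\[
\frac12\Big|\int\zeta\Sigma\Big|\le2\int\zeta k-2(1-6\delta)\Big|\int\zeta\,\omega_{12}\Big|
+C\int\zeta\rho+C\eta\int m+o(1)\,,
\]
where $C$ depends only on the bound for $|F_*|$. The integrals $\int m$ and $\int\zeta\omega_{12}$ are bounded, the second by \eqref{product}. Since $\delta$ and $\eta$ are arbitrarily small, \eqref{cell} follows.
\end{proof}

\subsection{Passage to the macroscopic scale}
We now let $\lambda_n\to0$ and $\kappa_n\to\infty$, and consider smooth fields with locally bounded energy in an open subset of $\R^4$. Along a subsequence $F_n\wk F$ in $L^2_{\rm loc}$, and $K_n$, $V_n$ and $F_n\otimes F_n$ converge weakly as measures. Symbols without the index $n$ denote the weak limits of the corresponding quantities. In particular $\rho$ is the weak limit of \eqref{defrho}.

\begin{proposition}[Macroscopic bounds]\label{prop:macro}
The following inequalities hold between measures.
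\begin{itemize}
\item[(a)] For all continuous vector fields $u,w$,
\begin{equation}\label{macroa}
2|F(u,w)|\le K(u,u)+K(w,w)\,.
\end{equation}
\item[(b)] Let the fields solve \eqref{AH}. Take components in a continuous orthonormal frame, and let $F_*$ be a continuous two-form with bounded components. Then
\begin{equation}\label{macrob}
|\Sigma|\le4(k-F_{12})+C_0\rho\,.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
First let $u$, $w$, the frame and $F_*$ be constant. By Lorentz invariance we may assume that the frame is the coordinate frame.

We claim that there is a function $\beta(\kappa)\to0$ such that \eqref{product} and \eqref{cell} hold with $o(1)$ replaced by $\beta(\kappa)(1+\int_\cO e)$. Here $\lambda=1$, the fields are arbitrary in \eqref{product}, and they are arbitrary solutions in \eqref{cell}. If the claim fails, there is a sequence with $\kappa\to\infty$ which violates one of the inequalities by at least $c(1+\int_\cO e)$, with $c>0$. By the results above, no subsequence has bounded energy. So $\int_\cO e\to\infty$, and \eqref{crude} gives
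\[
\Big|\int\zeta\,\omega\Big|\le C\int_\cO\Big(|F|+\frac{|j|}N\Big)=o\Big(\int_\cO e\Big).
\]
Since $K\ge0$ and $|\Sigma|\le k$, this contradicts the violation.

Apply the claim to the rescaled fields \eqref{scale}, multiply by a nonnegative test function of $z$, and integrate in $z$. The total error is $O(\beta(\kappa_n))$. Averaging at the scale $\lambda_n$ does not change weak limits, and $\omega_n-F_n\to0$ in distributions by \eqref{crude}. This proves (a) and (b) in the constant case.

Now write all the limit measures as densities with respect to one positive measure. Outside a null set, the inequalities hold between densities for a countable dense set of vectors, frames and forms. By continuity they hold there for all of them simultaneously, which gives the general case.
\end{proof}

Part (a) also controls the term $\cW$ in \eqref{coerc} at a single time.

\begin{lemma}\label{lem:W}
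Let $t_n\to t$, and suppose that the energies at time $t_n$ are bounded on an open ball. Then every weak limit of $\cW_n(t_n,\cdot)$ in that ball is a nonnegative measure.
\end{lemma}

\begin{proof}
Extend $\phi_n(t_n)$ and the spatial part of $A_n(t_n)$ to fields independent of time, with $A_t=0$, and apply Proposition \ref{prop:macro}(a). At a given point choose a positively oriented orthonormal basis $(f_1,f_2,\sn)$ of $\R^3$ with $v=|v|f_1$. The density of the limit of $\cW_n$ is at least
\[
\tfrac12\big(\gamma^{-1}K(f_1,f_1)+\gamma K(f_2,f_2)\big)-F(f_1,f_2)\,.
\]
This is nonnegative by the pointwise form of \eqref{macroa} with $u=\gamma^{-1/2}f_1$ and $w=\gamma^{1/2}f_2$.
\end{proof}

\section{Stability and the hydrodynamic limit}\label{sec:conv}

\subsection{Assumptions}
Fix $t_*>0$. We assume the following, with no condition at spatial infinity.
\begin{itemize}
\item[\textbf{(H1)}] $(\phi_n,A_n)$ are smooth solutions of \eqref{AH}--\eqref{defN} on $[0,t_*]\times\R^3$, with $\lambda_n\to0$ and $\kappa_n\to\infty$.
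\item[\textbf{(H2)}] $\bar F$ is a smooth solution of \eqref{MHD}--\eqref{constr} with $h=1$ on $[0,t_*]\times\R^3$.
\end{itemize}
For the stability estimate we also fix $R>t_*$ and assume that
\begin{equation}\label{enbound}
\sup_n\int_{|x|<R}e_n(0,x)\,dx<\infty\,.
\end{equation}
By \eqref{cone} the energy is then bounded on the time slices of the cone
\[
\mathcal C=\{0<t<t_*,\ |x|+t<R\}\,.
\]
Let $\chi(t,x)=\chi_0(|x|+t)$, where $\chi_0$ is smooth and nonincreasing, equals one on $(-\infty,R']$ and vanishes on $[R'',\infty)$, with $t_*<R'<R''<R$. The relative energy is
\[
\cE_n(t)=\int\chi\,\cJ_n^t\,dx\,.
\]

\subsection{The relative energy estimate}

\begin{lemma}[Bound for the relative stress]\label{lem:closure}
Assume {\rm\textbf{(H1)}}, {\rm\textbf{(H2)}} and \eqref{enbound}, and pass to a subsequence along which the weak limits of Proposition \ref{prop:macro} exist in $\mathcal C$. The limit $\cJ$ of $\cJ_n$ is future directed and causal, and
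\begin{equation}\label{closure}
|\del_\mu\cJ^\mu|\le C\cJ^t\qquad\text{in }\mathcal C\,,
\end{equation}
where $C$ depends only on $\bar F$ and $\mathcal C$. On any open set where $\cJ^t=0$ we have $T_n\wk\TT(\bar F)$.
\end{lemma}

\begin{proof}
Numerical indices now refer to the frame of Section \ref{sec:fluid}, and $a,a'\in\{1,2\}$. Let $\hat M$ be the weak limit of $M(F_n-\bar F)$. Then $2\hat M^{00}$ is the limit of $|F_n-\bar F|^2$, computed in this frame. All components of $\hat M$ are bounded by $\hat M^{00}$, and the vector $(\hat M^{i0})_{0\le i\le3}$ is causal. The components of $G$ are
\[
G^{03}=F_{12}\,,\quad G^{12}=F_{03}\,,\quad
p:=(G^{a3})=(-F_{02},F_{01})\,,\quad q:=(G^{0a})=(F_{23},F_{31})\,.
\]
Since $\cJ^i=\hat T^{i0}-G^{i3}$, the relative energy in the rest frame is
\[
X:=\cJ^0=\tfrac12(K_{00}+K_{33})+(k-F_{12})+V+\hat M^{00}.
\]
Each term is nonnegative, by \eqref{macroa}.

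For $l=0,3$, use \eqref{macroa} with $u=e_1+\alpha_1e_l$ and $w=e_2+\alpha_2e_l$. For all $\alpha\in\R^2$,
\[
0\le2(k-F_{12})+2\alpha_1(K_{l1}-F_{l2})+2\alpha_2(K_{l2}+F_{l1})+|\alpha|^2K_{ll}\,.
\]
In terms of densities this means
\begin{equation}\label{mixed}
(K_{l1}-F_{l2})^2+(K_{l2}+F_{l1})^2\le2(k-F_{12})K_{ll}\,.
\end{equation}
The spatial part of $(\cJ^i-\hat M^{i0})$ is $-(K_{01}-F_{02},\,K_{02}+F_{01},\,K_{03})$. By \eqref{mixed} its squared length is at most
\[
K_{00}\big(2(k-F_{12})+K_{33}\big)\le(X-\hat M^{00})^2.
\]
Thus $\cJ$ is a sum of two future directed causal vectors. In particular $X\le C\cJ^t$.

Next, \eqref{macroa} gives $F_{03}=O(X)$, and \eqref{macrob} with $F_*=\bar F$ gives $\Sigma=O(X)$. Together with \eqref{mixed} this determines $\hat T$ up to $O(X)$:
\begin{equation}\label{That}
\begin{gathered}
\hat T^{00}=F_{12}+X\,,\qquad \hat T^{33}=-F_{12}+O(X)\,,\qquad \hat T^{03},\ \hat T^{aa'}=O(X)\,,\\
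\hat T^{0a}=p^a+O(X)\,,\qquad \hat T^{3a}=-q^a+O(X)\,.
\end{gathered}
\end{equation}
The identity \eqref{id} is linear in $(\hat T,F)$, so it passes to the limit. Up to errors $O(X)$, its terms are
\begin{align*}
F(e_0,\bar I)&=-p^1\bar I^2+p^2\bar I^1,\\
\hat T^{ij}\Gamma_{i0j}&=-F_{12}\Gamma_{303}+p^a\Gamma_{00a}-q^a(\Gamma_{30a}+\Gamma_{a03})\,,\\
G^{ij}\Gamma_{i3j}&=-F_{12}\Gamma_{330}-p^a\Gamma_{33a}+q^a(\Gamma_{03a}-\Gamma_{a30})\,.
\end{align*}
By the antisymmetry of $\Gamma$ and by \eqref{frob}, the last two lines add up to $p^a(\Gamma_{00a}-\Gamma_{33a})$. By \eqref{force} this equals the first line. Hence $\del_\mu\cJ^\mu=O(X)$, which is \eqref{closure}.

Where $\cJ^t=0$ we have $X=0$. There $F=\bar F$, and \eqref{That} reduces to $\hat T=-b\,\Pi$. Since $T_n-\hat T_n$ is affine in $F_n$, it converges weakly to $M(\bar F)$. Therefore $T_n\wk\TT(\bar F)$.
\end{proof}

\begin{theorem}[Stability]\label{th:stab}
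Assume {\rm\textbf{(H1)}}, {\rm\textbf{(H2)}} and \eqref{enbound}. There is a constant $C$, depending only on $\bar F$ and $\mathcal C$, such that
\begin{equation}\label{stab}
\limsup_{n\to\infty}\ \sup_{0\le t\le t_*}\Big(\cE_n(t)+\int\chi\,|F_n-\bar F|^2\,dx\Big)
\le C\limsup_{n\to\infty}\cE_n(0)\,.
\end{equation}
If $\limsup\cE_n(0)\le0$, then $T_n\to\TT(\bar F)$ in distributions on $\mathcal C\cap\{\chi>0\}$. In this case we also have $(e_n,P_n)(t)\to(\bar e,\bar P)(t)$ in distributions on $\{\chi(t,\cdot)>0\}$, for every $t\in[0,t_*]$.
\end{theorem}

\begin{proof}
It suffices to argue along subsequences. By \eqref{id} and \eqref{cone}, the functions $\cE_n$ are uniformly bounded and uniformly Lipschitz. We may thus assume that $\cE_n\to\cE$ uniformly and that Lemma \ref{lem:closure} applies. Since $\cJ$ is future directed causal and $\del_t\chi+|\nabla\chi|\le0$, we have $\cJ^\mu\del_\mu\chi\le0$. For nonnegative $\vartheta\in C_c^\infty(0,t_*)$ it follows from \eqref{closure} that
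\[
-\int\vartheta'\cE\,dt=\int_{\mathcal C}\vartheta\,\big(\cJ^\mu\del_\mu\chi+\chi\,\del_\mu\cJ^\mu\big)
\le C\int_{\mathcal C}\vartheta\chi\,\cJ^t=C\int\vartheta\,\cE\,dt\,.
\]
Hence $0\le\cE(t)\le e^{Ct}\cE(0)$. If $t_n\to t$, then \eqref{coerc} and Lemma \ref{lem:W} give
\[
c\,\limsup_{n\to\infty}\int\big(\chi\,|F_n-\bar F|^2\big)(t_n,x)\,dx\le\cE(t)\,.
\]
This proves \eqref{stab}.

If $\cE(0)=0$, then $\cJ^t=0$ where $\chi>0$, and Lemma \ref{lem:closure} gives the convergence of $T_n$. By \eqref{cons} and \eqref{cone}, the integrals of $e_n$ and $P_n$ against a spatial test function are uniformly Lipschitz in time. So these quantities converge at every time, including the endpoints.
\end{proof}

\subsection{Convergence}
We say that the data are \emph{well prepared} if
\begin{itemize}
\item[\textbf{(H3)}] $(e_n,P_n,B_n)(0)\to(\bar e,\bar P,\bar B)(0)$ in distributions on $\R^3$.
\end{itemize}

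\begin{theorem}[Hydrodynamic limit]\label{th:limit}
Assume {\rm\textbf{(H1)}}, {\rm\textbf{(H2)}} and {\rm\textbf{(H3)}}. Then
\[
F_n\to\bar F\qquad\text{in }C\big([0,t_*];L^2_{\rm loc}(\R^3)\big).
\]
Moreover $\omega_n\to\bar F$ and $T_n\to\TT(\bar F)$ in distributions on $(0,t_*)\times\R^3$, and the convergence in {\rm\textbf{(H3)}} holds at every time $t\in[0,t_*]$.
\end{theorem}

\begin{proof}
Since $e_n\ge0$, hypothesis \textbf{(H3)} implies \eqref{enbound} for every $R$. By \eqref{affine} it also implies $\cE_n(0)\to0$. Apply Theorem \ref{th:stab} with $R'$ arbitrarily large. The statement about $\omega_n$ follows from \eqref{crude}.
\end{proof}

\begin{remark}[Parameters]
The error $\beta(\kappa)$ in the proof of Proposition \ref{prop:macro} does not depend on $\lambda$. This is why the size of the system, in units of the penetration depth, may grow arbitrarily fast compared with $\kappa$. On the other hand, the proof gives no rate of convergence, and it says nothing once $\bar F$ loses smoothness or \eqref{constr} fails.
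\end{remark}

\section{Well-prepared data and the force-free limit}\label{sec:data}

\subsection{Construction of initial data}
Cauchy data for \eqref{AH} consist of $\phi$, $D_t\phi$, the spatial part of $A$, and $E$, subject to Gauss's law
\begin{equation}\label{gauss}
\tfrac L2\div E+j_t=0\,.
\end{equation}
Smooth data satisfying \eqref{gauss} generate a global smooth solution. This is the theorem of Eardley and Moncrief \cite{EM82}; for data with no condition at spatial infinity see \cite{GK87}.

The strings must follow an arbitrary divergence-free field, and each must have the correct Lorentz contraction. We take them to be the zeros of a Gaussian field modeled on random holomorphic sections of a positive line bundle, cf.\ \cite{SZ99}.

\begin{theorem}[Well-prepared data]\label{th:data}
Assume {\rm\textbf{(H2)}}, and let $\lambda_n\to0$ and $\kappa_n\to\infty$ be arbitrary. Then there are solutions satisfying {\rm\textbf{(H1)}} and {\rm\textbf{(H3)}}.
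\end{theorem}

\begin{proof}
We work at $t=0$ and omit the index $n$. Estimates are locally uniform in $x$. Fix a smooth $A$ with $\curl A=\bar B$, so that $B=\bar B$. The complex one-form $\theta=e^1+ie^2$ satisfies $\langle\theta_\mu,\theta_\nu\rangle=(g-\Pi)_{\mu\nu}$.

\smallskip\noindent
\emph{Step 1: a Gaussian field.}
For $c\in\R^3$ let $z_c(x)=\sqrt{Nb(c)/2}\;\theta_j(c)(x-c)^j$. The one-form $\Im(\bar z_c\,dz_c)$ has constant curl $N\bar B(c)$. In the radial gauge at $c$ we therefore have
\[
NA=\Im(\bar z_c\,dz_c)+d\sigma_c+O(N|x-c|^2)
\]
with a smooth real function $\sigma_c$. For $z\in\mathbb C$, the sequences
\[
\Psi_l(z)=e^{-|z|^2/2}\frac{z^l}{\sqrt{l!}}\,,\qquad
\Psi'_l(z)=e^{-|z|^2/2}\frac{lz^{l-1}-\bar zz^l}{\sqrt{l!}}\,,\qquad l\ge0,
\]
are orthonormal in $\ell^2$, and $\big(d-i\Im(\bar z\,dz)\big)\Psi_l=\Psi'_l\,dz$.

Let $\chi_c$, $c\in N^{-1/3}\mathbb Z^3$, be translates of a real bump function at scale $N^{-1/3}$, with $\sum\chi_c^2=1$. Take independent standard complex Gaussian variables $a_{c,l}$ and put
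\[
\psi=\sum_{c,l}a_{c,l}\,\chi_c\,e^{i\sigma_c}\,\Psi_l(z_c)\,.
\]
Define $\psi'$ in the same way from $\Psi'_l$. Almost surely $\psi$ is smooth. At each point, $\psi$ and $\psi'$ are independent standard complex Gaussians, and
\begin{equation}\label{Dpsi}
D_j\psi=\sqrt{Nb/2}\;\theta_j\,\psi'+\xi_j\,,\qquad \EE|\xi_j|^2\le CN^{2/3},
\end{equation}
where $\xi_j$ is a linear combination of the $a_{c,l}$. Indeed, both $\nabla\chi_c$ and the error in the potential are $O(N^{1/3})$ on $\supp\chi_c$, and freezing $b$ and $\theta$ costs $O(N^{1/6})$.

\smallskip\noindent
\emph{Step 2: the scalar field.}
Let $\cN(z)=z(|z|^2+\kappa^{-2})^{-1/2}$. The form $\theta$ maps the plane $\sn^\perp\subset\R^3$ bijectively onto $\mathbb C$, so there is a smooth real vector field $u$ with $iu^j\theta_j=\theta_t$. With $\alpha=-\frac L2\div\bar E$ we define
\[
\phi=\cN(\psi)\,,\qquad D_t\phi=d\cN(\psi)[iu^jD_j\psi]+i\alpha\phi\,.
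\]
The map $\cN$ commutes with rotations, so $D_j\phi=d\cN(\psi)[D_j\psi]$. Since $|\psi|^2$ is exponentially distributed, the Hilbert-Schmidt norm of $d\cN(\psi)$ satisfies
\begin{equation}\label{HS}
\tfrac12\EE|d\cN(\psi)|^2=\frac12\int_0^\infty\Big(\frac1{s+\kappa^{-2}}+\frac{\kappa^{-4}}{(s+\kappa^{-2})^3}\Big)e^{-s}\,ds=L+O(1)\,.
\end{equation}
In the same way $\EE(1-|\phi|^2)^2\le\kappa^{-2}$, and thus $\EE V\le L^{-2}$.

Write $\xi_j$ as a multiple of $\psi$ plus a Gaussian independent of $\psi$. This shows that $\EE\big(|d\cN(\psi)|^2|\xi_j|^2\big)\le CLN^{2/3}$. By \eqref{Dpsi}, for all four values of $\mu$,
\[
\EE\big|D_\mu\phi-\sqrt{Nb/2}\;d\cN(\psi)[\theta_\mu\psi']\big|^2\le C(LN^{2/3}+L^2)=o(NL)\,,
\]
because $L/N=2\lambda^2\to0$. Averaging first over $\psi'$ gives
\[
\EE\big\langle d\cN(\psi)[\theta_\mu\psi'],d\cN(\psi)[\theta_\nu\psi']\big\rangle
=\tfrac12\EE|d\cN(\psi)|^2\,\langle\theta_\mu,\theta_\nu\rangle\,.
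\]
Since $\lambda^2N^2=NL/2$, we conclude from \eqref{HS} that $\EE K\to b(g-\Pi)$.

\smallskip\noindent
\emph{Step 3: the electric field.}
Let $H=\frac12\log(|\psi|^2+\kappa^{-2})$, so that $\EE H^2\le C$. The definition of $D_t\phi$ gives the exact formula $j_t=u\cdot\nabla H+\alpha|\phi|^2$. Hence \eqref{gauss} holds for
\[
E=\bar E+\frac2L\Big(-Hu+(1,0,0)\int_0^{x^1}\big(H\div u+\alpha(1-|\phi|^2)\big)(s,x^2,x^3)\,ds\Big),
\]
and $\EE|E-\bar E|^2\le CL^{-2}$. Together with Step 2 this shows that $\EE T\to\TT(\bar F)$. By \eqref{affine}, $\EE\cJ^t\to0$.

\smallskip\noindent
\emph{Step 4: choice of a realization.}
Fix $R>t_*$ and choose, for each $n$, a smooth realization with $\int_{|x|<R}\cJ^t_n\le o(1)$. By \eqref{coerc}, the bound \eqref{enbound} holds and $\cJ^t_n\ge-C$. By \eqref{coerc} and Lemma \ref{lem:W}, the weak limits of $\cJ^t_n$ are nonnegative in the open ball. These two facts give
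\[
\liminf_{n\to\infty}\int_{|x|<R}(1-\chi)\,\cJ^t_n\,dx\ge0\,,
\]
and so $\limsup\cE_n(0)\le0$ for every admissible $\chi$. Apply Theorem \ref{th:stab} to the solutions with these data. It shows that the convergence in \textbf{(H3)} holds in $\{|x|<R\}$. Since $|P_n|\le e_n$, this convergence can be tested on a countable family of functions. A diagonal argument in $R$ completes the proof.
\end{proof}

\subsection{Force-free electrodynamics}
When the field is large compared with the first critical field, the line tension becomes negligible.

\begin{theorem}[Force-free limit]\label{th:ffe}
Let $F^0$ be a smooth, spatially periodic solution of \eqref{MHD}--\eqref{constr} with $h=0$ on $[0,t_*]\times\R^3$. Let $\lambda_n\to0$ and $\kappa_n\to\infty$. Then there are positive numbers $h_n\to0$ and smooth solutions of \eqref{AH} such that
\[
h_nF_n\to F^0\ \text{ in }C\big([0,t_*];L^2_{\rm loc}\big)\,,\qquad
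h_n^2T_n\to M(F^0)\ \text{ in distributions.}
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lwp}, for small $h>0$ there are smooth solutions $F^h$ of \eqref{MHD}--\eqref{constr} on $[0,t_*]$ which converge uniformly to $F^0$ as $h\to0$. The field $F^h/h$ solves the same system with line tension one. Apply Theorems \ref{th:data} and \ref{th:limit} to it. We obtain solutions with $hF_n\to F^h$ and $h^2T_n\to M(F^h)+O(h)$. A diagonal sequence has the stated properties.
\end{proof}

\begin{remark}
Theorem \ref{th:ffe} is weaker than Theorem \ref{th:limit}. It asserts the existence of approximating solutions, and $h_n$ may tend to zero very slowly.
\end{remark}

\appendix

\section{Symmetric form of the limit system}\label{app:sym}

\begin{proposition}\label{prop:lwp}
Let $h\ge0$, and let $(E,B)$ be smooth periodic data satisfying $\div B=0$ and \eqref{constr}. Then \eqref{MHD}--\eqref{constr} has a unique smooth periodic solution $F^h$ for a short time. If $F^0$ exists on $[0,t_*]$, then so does $F^h$ for small $h$, and $F^h\to F^0$ uniformly.
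\end{proposition}

\begin{proof}
We follow Godunov's symmetrization of magnetohydrodynamics \cite{Go72}. For $W=(w,v)\in\R^3\times\R^3$ with $|v|<1$, let $\gamma=(1-|v|^2)^{-1/2}$. On the set where $b:=\gamma|w|-h>0$, put
\[
\cL=\tfrac12b^2,\qquad B=\cL_w=\gamma b\,\frac{w}{|w|}\,,\qquad P=\cL_v=b(b+h)\gamma^2v\,.
\]
Let a dot denote the derivative in a direction $(\dot w,\dot v)$, and let $\dot w_\perp$ be the part of $\dot w$ orthogonal to $w$. The Hessian of $\cL$ in this direction equals
\[
\Big(\dot b+b\,\frac{\dot\gamma}{\gamma}\Big)^2+bh\,\frac{\dot\gamma^2}{\gamma^2}
+b(b+h)\gamma^2|\dot v|^2+\frac{\gamma b}{|w|}\,|\dot w_\perp|^2,
\]
so it is positive definite. Consider the system
\begin{equation}\label{god}
\begin{aligned}
\del_tB+\del_j(v^jB)-(B\cdot\nabla)v&=0\,,\\
\del_tP+\del_j(v^jP)+\nabla\cL-(B\cdot\nabla)w&=0\,.
\end{aligned}
\end{equation}
It can be written as
\[
\cL_{WW}\,\del_tW+\big((v^j\cL)_{WW}-B^j\mathsf S\big)\del_jW=0\,,\qquad \mathsf S(w,v)=(v,w)\,.
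\]
This system is symmetric hyperbolic, with coefficients depending smoothly on $h$. Local existence, uniqueness, and continuous dependence on the data and on $h$ over compact intervals of existence follow from the standard theory \cite{Ka75}.

Solutions of \eqref{god} satisfy
\[
\del_t\div B+\div(v\div B)=0\,,\qquad (\del_t+v\cdot\nabla+2\div v)(P\cdot B)=0\,.
\]
So the constraints $\div B=0$ and $v\cdot B=0$ propagate. Under them, $E=B\times v$ satisfies \eqref{constr}, and the first equation in \eqref{god} is Faraday's law. Moreover
\[
\TT^{ti}=P^i,\qquad \TT^{ij}=\cL\,\delta^{ij}+P^iv^j-w^iB^j,\qquad \TT^{tt}=w\cdot B+v\cdot P-\cL\,.
\]
Thus the second equation is the conservation of momentum. The scalar product of \eqref{god} with $(w,v)$ gives $\del_t\TT^{tt}+\div P=0$. Conversely, a smooth solution of \eqref{MHD}--\eqref{constr} solves \eqref{god} with $v=E\times B/|B|^2$ and $w=(b+h)B/(\gamma|B|)$.
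\end{proof}

\end{document}
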